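\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{exa}[thm]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ext}{\textstyle\bigwedge}

\title[Codes of partitions and secant lines of Grassmannians]
{Codes of partitions, secant lines of Grassmannians and sums of two $\tau$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

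\begin{abstract}
We study operators that move a symbol from the code of one partition to the code of
another, acting on any number of codes at once. With them we prove that the ideal of the
variety of secant lines of every complex Grassmannian, in its Pl\"ucker embedding, is
generated by cubics. This was expected in general, and known for subspaces of dimension
or codimension at most three. The generators are explicit: they are the coefficients of
two trilinear analogues of the Pl\"ucker relations. We also decompose the coordinate
ring of the variety, and find all polynomial relations among the Schur function
coefficients of a sum of two $\tau$-functions for the KP hierarchy.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Carrell and Goulden~\cite{cg} describe Bernstein's operator~\cite[p.~95]{mac}
\begin{equation}\label{bern}
\bB(t)=\sum_{r\in\bbZ}\bB_rt^r=\exp\Big(\sum_{i\ge1}\frac{t^i}{i}p_i\Big)
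\exp\Big(-\sum_{i\ge1}t^{-i}\frac{\partial}{\partial p_i}\Big)
\end{equation}
by means of the \emph{code} of a partition, the string of up-steps U and right-steps R
along the boundary of its diagram. Applied to a Schur function, $\bB(t)$ switches one R
to U in all possible ways, with signs, and its adjoint switches one U to R. They use
this to write the Pl\"ucker relations as a sum over pairs of opposite switches. Let
$E_{ij}$ be the operator on tuples of codes that takes a U from the $j$th code and puts
it in the same position of the $i$th code. Their form of the relations says that a
vector $z\in\ext^k\bbC^n$ lies in the cone $X$ over the Grassmannian if and only if
\begin{equation}\label{pluck}
E_{12}(z\otimes z)=0 .
\end{equation}

In this paper we apply the same operators to the \emph{secant variety} $\sigma$, the
Zariski closure of $\{x+y:x,y\in X\}$. Our main result, Theorem~\ref{main}, states that
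for all $k$ and $n$ the ideal of $\sigma$ is generated by the cubic equations
\begin{equation}\label{cubics}
E_{12}^2E_{13}E_{23}(z\otimes z\otimes z)=0,\qquad
E_{21}^2E_{31}E_{32}(z\otimes z\otimes z)=0 .
\end{equation}
For equations of degree $d$ we work with $d$ codes. A product of commuting switches is
then a bipartite graph on $d$ vertices, and a connected graph singles out one way of
distributing the $d$ tensor factors between $x$ and $y$. We work over $\bbC$ throughout.

There are two further results. Theorem~\ref{ring} gives the multiplicity of each
irreducible representation in the coordinate ring of $\sigma$. Theorem~\ref{kp} rewrites
\eqref{cubics} with the operator~\eqref{bern}, as a pair of trilinear equations that
account for every polynomial relation satisfied by sums of two $\tau$-functions for the
KP hierarchy.

The equations of secant varieties of homogeneous spaces have been studied extensively.
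Raicu~\cite{r} proved that the variety of secant lines of a Segre--Veronese variety has
an ideal generated by cubics, completing work of Landsberg and Manivel~\cite{lm} and
others. The same holds for sufficiently positive embeddings of any smooth projective
variety~\cite{clps}, but it can fail for minimal embeddings, and does fail for spinor
varieties~\cite{lw,m}. For Grassmannians, the case $k=2$ is the classical one of
$6\times6$ Pfaffians, and the case $k=3$ is due to Landsberg and Weyman~\cite{lw}.
Manivel and Micha\l ek~\cite{mm} determined the cubics in the ideal for all $k$, and
recorded the expectation that they generate it. Draisma and Eggermont~\cite{de} showed
that each secant variety is cut out as a set in degree bounded independently of $k$ and
$n$, and Laudone~\cite{l} obtained such a bound for the ideal. Neither bound is
explicit.

Several of our tools come from elsewhere. The switches are the free fermions of soliton
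theory~\cite{mjd}, and the action of $\GL_d$ that they generate is that of skew Howe
duality~\cite{h}. The description of a secant ideal by polarization is from~\cite{lm}.
The idea of using connected bipartite graphs to separate the terms of the polarization
is from Raicu's work~\cite{r}, where the graphs encode tableaux rather than operators.

The paper is organized as follows. Section~\ref{sec2} sets up codes and switching
operators. In Section~\ref{sec3} we study products of switches in an arbitrary
representation of $\GL_d$, and prove the main result. Section~\ref{sec4} treats the
coordinate ring, and Section~\ref{sec5} gives the application to $\tau$-functions.

\section{Codes and switching operators}\label{sec2}

We write $|\ka|$ for the size of a partition $\ka$, $l(\ka)$ for its number of parts,
$\ka'$ for its conjugate, and $S_\ka$ for the corresponding Schur functor. Let
$V=\bbC^n$, with basis $\ep_1,\ldots,\ep_n$. Given $k$, we number the symbols in the code
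of $\ka$ so that the U's are in positions $\ka_i+k+1-i$, $i\ge1$. If $\ka$ fits in a
$k\times(n-k)$ rectangle, then every position $q\le0$ holds U, every position $q>n$ holds
R, and the \emph{window} $1,\ldots,n$ contains exactly $k$ U's. For these $\ka$, the
vectors
$$\ep_\ka=\ep_{\ka_1+k}\wedge\ep_{\ka_2+k-1}\wedge\cdots\wedge\ep_{\ka_k+1}$$
form a basis of $\ext^kV$.

Let $\psi_q$ be exterior multiplication by $\ep_q$ on the left, and let $\psi_q^*$ be its
adjoint. Thus $\psi_q$ switches an R in position $q$ to U, with a factor $-1$ for each
later U, and gives $0$ if that position already holds U. If we identify $\ep_\ka$ with
the Schur function $s_\ka$, then \cite[Theorem~3.4]{cg} says that
\begin{equation}\label{dict}
\psi_q=\bB_{q-k-1},\qquad \psi_q^*=\bB^{\perp}_{q-k}\qquad\text{on }\ext^kV,
\end{equation}
where $\perp$ denotes the adjoint. For example, with $k=2$ and $n=5$, the window of
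$(2,1)$ is RURUR. The operator $\psi_3$ changes it to RUUUR with sign $-1$, in agreement
with $\bB_0s_{(2,1)}=-s_{(1,1,1)}$.

To handle $d$ codes, identify $(\ext V)^{\otimes d}$ with $\ext(V\otimes\bbC^d)$. The
group $\GL_d$ acts on this space. For $i\ne j$, the matrix unit $E_{ij}$ in its Lie
algebra acts on $\ext^{k_1}V\otimes\cdots\otimes\ext^{k_d}V$ as the \emph{switching
operator}
\begin{equation}\label{switch}
E_{ij}=\pm\sum_{q=1}^n(\psi_q\text{ in factor }i)\,(\psi_q^*\text{ in factor }j),
\end{equation}
where the sign depends only on $i,j,k_1,\ldots,k_d$.

We use the following terminology. A \emph{module} is a finite-dimensional rational
representation. Let $D=\{1,\ldots,d\}$. For $A\subseteq D$, write $\GL_A$ for
$\GL(\bbC^A)\subseteq\GL_d$, and abbreviate $A\setminus\{w\}$ and $A\cup\{w\}$ to $A-w$
and $A+w$. A $\PGL_d$-module is a $\GL_d$-module on which the scalar matrices act
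trivially. The symmetric group $\fS_d$ acts through permutation matrices. A
\emph{splitting} of a set is an unordered pair $\pi=\{A,B\}$ of complementary subsets,
one of which may be empty. For a splitting of $D$ and a $\PGL_d$-module $W$, let $W^\pi$
be the space of vectors fixed by $\GL_A\times\GL_B$.

We say that $f\in W$ \emph{splits} if $f\in\sum_\pi W^\pi$. We say that $f$ is
\emph{admissible} if it has weight zero, is fixed by $\fS_d$, and satisfies
\begin{equation}\label{adm}
E_{ij}^2E_{il}E_{jl}\,f=0,\qquad E_{ji}^2E_{li}E_{lj}\,f=0
\qquad\text{for all distinct }i,j,l\in D.
\end{equation}

\begin{pro}\label{easy}
Every vector that splits satisfies~\eqref{adm}.
\end{pro}

\begin{proof}
Let $f\in W^\pi$. Two of $i,j,l$ lie in the same block of $\pi$. If $l$ is one of them,
then one of the commuting operators $E_{il}$, $E_{jl}$ annihilates $f$. Otherwise
$E_{ij}f=0$, and $E_{ij}^2E_{il}E_{jl}f=E_{ij}E_{il}^2f=E_{il}^2E_{ij}f=0$. The second
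equation is proved in the same way.
\end{proof}

Now fix $0<k<n$, let $X\subseteq\ext^kV$ be the cone of decomposable vectors, and put
$$F_d=\ext^{kd}(V\otimes\bbC^d)\otimes{\det}^{-k}.$$
This is a $\PGL_d$-module whose zero weight space is $(\ext^kV)^{\otimes d}$. On that
space $\fS_d$ permutes the factors without signs, since the determinant cancels the sign
$(-1)^{k^2}$ produced by a transposition. The skew Cauchy formula (see~\cite{h}) is
\begin{equation}\label{skew}
\ext(V\otimes\bbC^d)=\displaystyle\bigoplus_\ka S_\ka V\otimes S_{\ka'}\bbC^d .
\end{equation}

\begin{pro}\label{span}
For $\pi=\{A,B\}$, the space $F_d^\pi$ is spanned by the tensors that have a vector
$x\in X$ in every position of $A$, and a vector $y\in X$ in every position of $B$.
\end{pro}

\begin{proof}
By~\eqref{skew}, the vectors of $\ext(V\otimes\bbC^A)$ on which $\GL_A$ acts by $\det^k$
form an irreducible $\GL(V)$-module. It contains the tensors $x^{\otimes|A|}$, $x\in X$,
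so it is their span. The same is true for $B$, and $\ext(V\otimes\bbC^d)$ is the tensor
product of the two exterior algebras.
\end{proof}

\section{Switching operators and the secant variety}\label{sec3}

Our aim is to show that every admissible vector splits. The main result is the case
$W=F_d$ of this statement.

\subsection{Representations of the general linear group}

We refer to~\cite{gw} for the standard results listed here. Let $C$ be a finite set, and
let $W_\la$ be the irreducible $\GL_C$-module with highest weight
$\la=(\la_1\ge\cdots\ge\la_{|C|})$. For a partition $\mu$ with $2l(\mu)\le|C|$, put
$$[\mu]=(\mu_1,\ldots,\mu_{l(\mu)},0,\ldots,0,-\mu_{l(\mu)},\ldots,-\mu_1).$$
Let $\{A,B\}$ be a splitting of $C$ into nonempty sets, with $a=|A|$. The elements
$E_{ij}$, $i\in A$, $j\in B$, commute, and generate a polynomial algebra $\cA(A,B)$.

\begin{itemize}
\item[(R1)] Grade $W_\la$ by the eigenvalues of $\sum_{i\in A}E_{ii}$. The nonzero pieces
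have consecutive degrees, and $\cA(A,B)_1$ applied to a nonzero piece spans the next
piece. The \emph{top piece} has degree $\la_1+\cdots+\la_a$, and consists of all vectors
annihilated by $\cA(A,B)_1$. It is the irreducible $\GL_A\times\GL_B$-module with highest
weights $(\la_1,\ldots,\la_a)$ and $(\la_{a+1},\ldots,\la_{|C|})$. In particular, each
nonzero homogeneous vector is sent to a nonzero vector of the top piece by some monomial
in $\cA(A,B)$.
\item[(R2)] As a $\GL_A\times\GL_B$-module, $\cA(A,B)_N$ is the direct sum of
$S_\mu\bbC^A\otimes(S_\mu\bbC^B)^*$ over the partitions $\mu$ of $N$ with
$l(\mu)\le\min(|A|,|B|)$.
\item[(R3)] For $w\in C$, the restriction of $W_\la$ to $\GL_{C-w}$ is multiplicity-free.
Its highest weights are the $\gamma$ with $\la_i\ge\gamma_i\ge\la_{i+1}$ for all $i$.
\item[(R4)] The space of $\GL_A\times\GL_B$-fixed vectors in $W_\la$ has dimension one if
$\la=[\mu]$ with $l(\mu)\le\min(|A|,|B|)$, and is zero otherwise.
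\end{itemize}

When the entries of $\la$ have sum zero, let $e(\la)$ be the sum of the positive entries.
Equivalently, $e(\la)=\max_a(\la_1+\cdots+\la_a)$.

We also need a polynomial model. Let $\cQ_d^e$ be the space of polynomials in vectors
$x_1,\ldots,x_d,y_1,\ldots,y_d\in\bbC^e$ that are homogeneous of degree $e$ in the $x$'s
and of degree $e$ in the $y$'s. Let $\GL_d$ act on the indices of the $x$'s, and dually on
those of the $y$'s. Then $\cQ_d^e$ is a $\PGL_d$-module containing
$(\bbC^d)^{\otimes e}\otimes(\bbC^{d*})^{\otimes e}$, and hence every $W_\la$ with
$e(\la)=e$. For $A\subseteq D$, define the $e\times e$ matrix
$$P_A=\sum_{i\in A}x_iy_i^{T}.$$
By the first fundamental theorem of invariant theory, the vectors of $\cQ_d^e$ fixed by
$\GL_A\times\GL_{D\setminus A}$ are the polynomials of degree $e$ in the entries of $P_A$
and $P_D$.

\subsection{A combinatorial treatment of products of switches}

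By a \emph{monomial on} $C\subseteq D$ we mean a monomial in $\cA(A,B)$ for some
splitting $\{A,B\}$ of $C$. We regard it as a bipartite multigraph with vertex set $C$,
with an edge from $i$ to $j$ for each factor $E_{ij}$. It is \emph{connected}, or a
\emph{tree}, if this graph is. A connected monomial determines the splitting $\{A,B\}$,
which we call its \emph{sides}.

Let $f$ be a vector of weight zero in a $\PGL_d$-module. Its \emph{height} $\hgt_Cf$ is
the largest degree of a monomial on $C$ that does not annihilate $f$, with
$\hgt_C0=-\infty$. The vectors whose weights vanish outside $C$ form a $\PGL_C$-module
containing $f$. We decompose it into irreducibles, and speak of the
$C$-\emph{components} of $f$.

\begin{lem}\label{height}
Let $f\ne0$ have weight zero.
\begin{itemize}
\item[(a)] The height $\hgt_Cf$ is the largest $e(\gamma)$ such that $f$ has a nonzero
$C$-component in a module of highest weight $\gamma$.
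\item[(b)] Suppose that $f$ is fixed by $\GL_A\times\GL_B$, where $\{A,B\}$ is a splitting
of $C$. Then each such $\gamma$ is of the form $[\nu]$ with $l(\nu)\le\min(|A|,|B|)$, and
the height is attained by a monomial in $\cA(A,B)$. Moreover, $f$ is annihilated by every
connected monomial on $C$ whose sides are not $\{A,B\}$.
\end{itemize}
\end{lem}

\begin{proof}
Part~(a) follows from (R1), and the first assertion of~(b) follows from (R4) and (R1). A
connected monomial whose sides are not $\{A,B\}$ has an edge inside $A$ or inside $B$. The
corresponding factor annihilates $f$, and all the factors commute.
\end{proof}

The next lemma says that a vector of large height is always detected by a tree.

\begin{lem}\label{tree}
Let $c=|C|\ge2$. If $\hgt_Cf\ge c-1$, then $mf\ne0$ for some tree $m$ on $C$.
\end{lem}

\begin{proof}
We use induction on $c$, the case $c=2$ being trivial. Passing to a $C$-component, we may
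assume that $f$ lies in an irreducible $\PGL_C$-module $W_\la$ with $e(\la)\ge c-1$. Some
monomial with $c-1$ edges does not annihilate $f$, and it has a vertex $w$ of degree at
most one. Hence $\hgt_{C-w}f\ge c-2$. By induction, there is a tree $m\in\cA(A,B)$ on
$C-w$ with $g=mf\ne0$.

For $i\in A$ and $j\in B$, both $E_{iw}m$ and $E_{wj}m$ are trees on $C$. Suppose that
they all annihilate $f$. Then $g$ is annihilated by all $E_{iw}$ and $E_{wj}$, and so also
by $E_{ij}=[E_{iw},E_{wj}]$. By (R1), $g$ lies in the top piece for $(A,B+w)$ and in the
top piece for $(A+w,B)$. With $a=|A|$, this gives
$$\la_1+\cdots+\la_a=\la_1+\cdots+\la_{a+1}=c-2 .$$
Thus $\la_{a+1}=0$ and $e(\la)=c-2$, a contradiction.
\end{proof}

\begin{lem}\label{generate}
Let $\{A,B\}$ be a splitting of $C$ into nonempty sets, and let $N\ge|C|-1$. Then the
connected monomials in $\cA(A,B)_N$ generate it as a $\GL_A\times\GL_B$-module.
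\end{lem}

\begin{proof}
A multiple of a connected monomial is connected, so we may take $N=|C|-1$. The submodule
generated by the trees is a sum of some of the summands in (R2). Suppose that it omits
the summand indexed by $\mu$. Applying the automorphism $E_{ij}\mapsto-E_{ji}$, we see
that the same is true in $\cA(B,A)_N$.

Let $u\ne0$ be fixed by $\GL_A\times\GL_B$ in $W_{[\mu]}$. The map $m\mapsto mu$ is
equivariant from $\cA(A,B)_N$ to the top piece, which is isomorphic to the omitted
summand. So all trees in $\cA(A,B)$ annihilate $u$, and likewise all trees in
$\cA(B,A)$. The other trees on $C$ annihilate $u$ by Lemma~\ref{height}(b). Since
$\hgt_Cu=|\mu|=|C|-1$, this contradicts Lemma~\ref{tree}.
\end{proof}

\subsection{Maps that commute with most switches}

Let $B$ be a set with at least two elements, let $w\in B$, and let $M,M'$ be
$\GL_B$-modules. The \emph{layer} $M_r$ is the subspace of $M$ on which $E_{ww}$ acts by
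$-r$. A $w$-\emph{map} is a linear map $\theta:M\to M'$ that commutes with $\GL_{B-w}$
and with $E_{ww}$. It is \emph{compatible at} $r$ if, for all $j\in B-w$,
\begin{equation}\label{compat}
\theta E_{wj}=E_{wj}\theta\ \text{ on }M_r,\qquad
\theta E_{jw}=E_{jw}\theta\ \text{ on }M_{r-1}.
\end{equation}

\begin{lem}\label{rigid}
Let $M$ and $M'$ be irreducible, and let $s\ge2$. A $w$-map that is compatible at
$2,\ldots,s$ agrees with a $\GL_B$-homomorphism on $M_1\oplus\cdots\oplus M_s$.
\end{lem}

\begin{proof}
We may assume that $\theta(M_r)\ne0$ for some $r$ with $1\le r\le s$. Let $Z$ be the
centralizer of $E_{ww}$ in the enveloping algebra of $\mathfrak{gl}_B$. By the
Poincar\'e--Birkhoff--Witt theorem, $Z$ is generated by $E_{ww}$, $\mathfrak{gl}_{B-w}$
and the products $E_{iw}E_{wj}$ with $i,j\in B-w$. These products may be replaced by the
products $E_{wj}E_{iw}$. Since $\theta$ is compatible at $r$ or at $r+1$, its restriction
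to $M_r$ commutes with $Z$.

Let $G\subseteq M\oplus M'$ be the submodule generated by the graph of this restriction.
Then the layer $G_r$ is the graph itself. Since $M'_r\ne0$, the module $G$ does not
contain $M'$, and so $G\cap M'=0$. Also $G$ projects onto $M$. Therefore $G$ is the graph
of a homomorphism $\phi$, and $\theta-\phi$ vanishes on $M_r$. By (R1), the two neighbours
of a nonzero layer are spanned by its images under the $E_{wj}$ and the $E_{jw}$, and the
nonzero layers are consecutive. Now~\eqref{compat} shows that $\theta-\phi$ vanishes on
$M_1,\ldots,M_s$.
\end{proof}

We shall obtain compatibility by comparing a $w$-map with a $v$-map, where $v\in B-w$.
Write $M_{r,t}$ for the subspace of $M_r$ on which $E_{vv}$ acts by $-t$.

\begin{lem}\label{two}
Let $b=|B|-1\ge2$, and suppose that $\sum_{j\in B}E_{jj}$ acts by $-N$ on $M$ and $M'$.
Let $r<N$ and $T\ge1$ be integers with
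\begin{equation}\label{room}
b(T+1)>N-r+1 .
\end{equation}
If a $w$-map $\theta$ agrees with a $v$-map on $M_{r,t}\oplus M_{r-1,t}$ for all
$1\le t\le T$, then $\theta$ is compatible at $r$.
\end{lem}

\begin{proof}
Fix $j\in B-v-w$, and put $\delta=\theta E_{wj}-E_{wj}\theta:M_r\to M'_{r-1}$. A $v$-map
commutes with $E_{wj}$, so $\delta$ vanishes on $M_{r,t}$ for $1\le t\le T$. Also
$\delta$ commutes with the operators $E_{vi}$, $i\in B-v-w$, each of which lowers $t$ by
one. Since $N-r>0$, every irreducible $\GL_{B-w}$-summand of $M_r$ has a nonzero piece
with $t\ge1$. By (R1), the spaces $M_{r,t}$ with $t\le0$ are therefore spanned by images
of $M_{r,1}$ under products of the $E_{vi}$. So $\delta$ vanishes on $M_{r,t}$ for all
$t\le T$.

Suppose that $\delta\ne0$. Choose a nonzero weight vector $y$ in its image, with
$E_{ii}y=-t_iy$, such that $t_v$ is as small as possible. Then $t_v\ge T+1$. For
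$i\in B-v-w$ we have $E_{vi}y=0$ by minimality, so $t_i\ge t_v$ by the representation
theory of $\mathfrak{sl}_2$. Hence
$$N-r+1=\sum_{i\in B-w}t_i\ge b(T+1),$$
contrary to~\eqref{room}. This proves the first equation of~\eqref{compat} for $j\ne v$,
and the case $j=v$ follows on conjugating by a permutation of $B-w$.

Finally, give $M$ and $M'$ Hermitian inner products invariant under the unitary group.
The adjoints of the two maps satisfy the hypotheses of the lemma, with $M$ and $M'$
interchanged. The first equation of~\eqref{compat} for $\theta^*$ is the adjoint of the
second equation for $\theta$.
\end{proof}

\subsection{The splitting of admissible vectors}

We argue by induction on $d$. In the next three propositions we assume that $d\ge3$ and
that
\begin{equation}\label{ind}
\text{every admissible vector in a $\PGL_{d-1}$-module splits.}
\end{equation}
In all three, $f$ is an admissible vector in an irreducible $\PGL_d$-module $W=W_\la$,
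and $e=e(\la)$.

\begin{pro}\label{small}
If $e\le d$, then $f$ splits.
\end{pro}

\begin{proof}
Since $W$ is a direct summand of $\cQ_d^e$, it is enough to show that $f$ splits in
$\cQ_d^e$. Setting $x_d=y_d=0$ in $f$ gives an admissible vector of $\cQ^e_{d-1}$.
By~\eqref{ind}, and averaging over $\fS_{d-1}$, this vector has the form
$$\sum_{A\subseteq D-d}g_{|A|}(P_A,P_{D-d}),$$
where $g_0,\ldots,g_{d-1}$ are homogeneous polynomials of degree $e$. Define
$\tilde g_0=0$ and $\tilde g_{a+1}=g_a-\tilde g_a$, and put
\begin{equation}\label{lift}
\tilde f=\sum_{A\subseteq D}\tilde g_{|A|}(P_A,P_D).
\end{equation}
Then $\tilde f$ splits, is fixed by $\fS_d$, and agrees with $f$ when $x_d=y_d=0$.

By symmetry, $f-\tilde f$ vanishes when $x_i=y_i=0$, for any one $i$. As it has weight
zero, each of its terms has positive degree in $x_i$ and in $y_i$, for every $i$. If $e<d$,
it follows that $f=\tilde f$. If $e=d$, it follows that
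$f-\tilde f=Q(x_1y_1^T,\ldots,x_dy_d^T)$ for a symmetric multilinear form $Q$ on
matrices. By polarization,
$$f-\tilde f=\frac1{d!}\sum_{A\subseteq D}(-1)^{d-|A|}Q(P_A,\ldots,P_A),$$
and this splits.
\end{proof}

For $e>d$, we first split $f$ up to an error of small height. For $w\in D$, let $L_w$ be
the space of weight zero vectors $g\in W$ with $\hgt_{D-w}g\le d-2$. Thus $L_w$ is
annihilated by every monomial on $D$ that has at least $d-1$ edges not meeting $w$.

\begin{pro}\label{key}
If $e>d$, then $f\in L_w+\sum_\pi W^\pi$ for every $w\in D$.
\end{pro}

\begin{proof}
By~\eqref{ind}, for each $v\in D$ we can write $f$ as a sum of weight zero vectors indexed
by the splittings of $D-v$, each fixed by the corresponding product of two general linear
groups. If $d=3$, we take the sum whose only nonzero term is $f$, indexed by the splitting
into two singletons. Let $h$ be the term for $v=w$ and a splitting $\{A,B'\}$ of $D-w$,
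and put
$$a=|A|\le b=|B'|,\qquad B=B'+w,$$
so that $a+b=d-1$. It suffices to show that $h\in L_w+\sum_\pi W^\pi$. We may assume that
$h\ne0$, and that $a\ge1$, since $h\in L_w$ when $a=0$.

Twisting $W$ by $g\mapsto(g^T)^{-1}$ replaces $\la$ by $(-\la_d,\ldots,-\la_1)$, and
preserves admissibility, heights and all the fixed spaces in question. So we may also
assume that
\begin{equation}\label{orient}
N:=\la_1+\cdots+\la_a\ \ge\ -(\la_{d-a+1}+\cdots+\la_d).
\end{equation}

\emph{Step 1: replacing vectors by maps.} Let $\al=(\la_1,\ldots,\la_a)$, and let $M'$ be
the irreducible $\GL_B$-module with highest weight $(\la_{a+1},\ldots,\la_d)$. By (R1),
$m\mapsto mh$ is a nonzero $\GL_A$-map from $\cA(A,B)_N$ to the top piece of $W$. By (R2),
$\al$ is therefore a partition, and the top piece is $S_\al\bbC^A\otimes M'$. Put
$M=(S_\al\bbC^B)^*$, and let $\mathrm{pr}$ be the projection of $\cA(A,B)_N$ onto
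$S_\al\bbC^A\otimes M$. By Schur's lemma, each $\GL_A$-fixed vector $g\in W$ of weight zero
determines a linear map $\theta_g:M\to M'$ such that
$$mg=(1\otimes\theta_g)(\mathrm{pr}\,m),\qquad m\in\cA(A,B)_N .$$
The assignment $g\mapsto\theta_g$ is linear and injective, and $\theta_g$ commutes with
every element of $\GL_B$ that fixes $g$. In particular, $\theta_h$ is a $w$-map. The
monomials with $r$ edges at $w$ project to a spanning set of $S_\al\bbC^A\otimes M_r$.

Put $\rho=N-d+1$. We claim that a weight zero vector $g$ fixed by $\GL_A\times\GL_{B'}$
lies in $L_w$ if $\theta_g$ vanishes on $M_r$ for $0\le r\le\rho$. Otherwise, by
Lemma~\ref{height}(b), some monomial of degree $d-1$ in $\cA(A,B')$ does not annihilate
$g$. By (R1), neither does some multiple of it in $\cA(A,B)_N$. This multiple has at most
$\rho$ edges at $w$, which proves the claim. It remains to remove these layers of
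$\theta_h$ by subtracting vectors that split. If $\rho\le0$, we go directly to Step~4.

\emph{Step 2: compatibility.} Let $s=\rho+1$ if $a<b$, and $s=\rho$ if $a=b$. In the
second case~\eqref{orient} gives $\la_{a+1}\le0$. Since $\la_a\ge0$, we then have $N=e>d$.
So $s\ge2$ in both cases. We show that $\theta_h$ is compatible at each $r$ with
$2\le r\le s$.

Suppose first that $d=3$, so $A=\{i\}$, $B'=\{j\}$ and $h=f$. The layer $M_r$ is spanned
by $E_{ij}^{N-r}E_{iw}^r$, and $r\le N-2$. For $E\in\mathfrak{gl}_B$ we have
$E(mf)-[E,m]f=mEf$. Hence~\eqref{compat} amounts to
$$E_{ij}^{N-r}E_{iw}^rE_{wj}f=0,\qquad E_{ij}^{N-r+1}E_{iw}^{r-1}E_{jw}f=0,$$
and both equations follow from~\eqref{adm}.

Now suppose that $d\ge4$, so $b\ge2$. Choose $v\in B'$, and put $B''=B'-v$. Let $h'$ be
the term indexed by $\{A,B-v\}$ in the decomposition of $f$ for $v$. Then $\theta_{h'}$ is
a $v$-map. Let $m=m_0E_{iv}E_{i'w}$, where $i,i'\in A$ and $m_0\in\cA(A,B'')$ is a tree on
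$D-v-w$. Then $m$ is divisible by a tree on $D-w$, and by a tree on $D-v$. By
Lemma~\ref{height}(b),
$$mh=mf=mh'.$$
Thus every such $m_0$ annihilates the span of the vectors $E_{iv}E_{i'w}(h-h')$. This span
is stable under $\GL_A\times\GL_{B''}$, so by Lemma~\ref{generate} it is annihilated by
all of $\cA(A,B'')_{d-3}$. Consequently,
$$\theta_h=\theta_{h'}\ \text{ on }M_{r',t}\qquad\text{whenever }r',t\ge1\text{ and }
r'+t\le N-d+3 .$$
We apply Lemma~\ref{two} with $T=N-d+3-r=\rho+2-r$. Since $N-r+1=T+a+b-1$,
condition~\eqref{room} is equivalent to $(b-1)T\ge a$. If $a<b$, this holds because
$T\ge1$. If $a=b$, it holds because $T\ge2$ and $b\ge2$. Also $N-r=T+d-3>0$. So $\theta_h$
is compatible at $r$.

\emph{Step 3: the layers $1,\ldots,\rho$.} By Lemma~\ref{rigid}, $\theta_h$ agrees on
these layers with a $\GL_B$-homomorphism $\phi$. If $\phi\ne0$, then $M\cong M'$, which
means that $\la=[\al]$. By (R4), there is then a nonzero $u\in W^{\{A,B\}}$. The map
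$\theta_u$ is a nonzero $\GL_B$-homomorphism, so we can scale $u$ to make $\theta_u=\phi$.
Replacing $h$ by $h-u$, we may assume in all cases that $\theta_h$ vanishes on
$M_1,\ldots,M_\rho$.

\emph{Step 4: the layer $0$.} Suppose that $\theta_h(M_0)\ne0$. Then $\hgt_{D-w}h\ge N$.
By Lemma~\ref{height}, the restriction of $W$ to $\GL_{D-w}$ has a highest weight $[\nu]$
with $l(\nu)\le a$ and $|\nu|\ge N$. By (R3),
$$\nu_i\le\la_i,\quad \nu_i\le-\la_{d+1-i}\quad(1\le i\le a),\qquad
\la_i=0\quad(a+2\le i\le d-a-1).$$
By~\eqref{orient}, these inequalities for $\nu_i$ are all equalities. The entries of $\la$
have sum zero, so $\la_{a+1}=-\la_{d-a}$. Thus $\la=[\mu]$ with $l(\mu)\le\min(a+1,b)$.

By (R4), there is a nonzero $u'\in W^{\{A+w,B'\}}$. It is annihilated by $E_{iw}$ for
$i\in A$, so the nonzero $w$-map $\theta_{u'}$ vanishes on every layer except $M_0$. Now
$M_0=(S_\al\bbC^{B'})^*$ is irreducible for $\GL_{B'}$, and $M'$ is multiplicity-free. So
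we can scale $u'$ to make $\theta_{u'}=\theta_h$ on $M_0$. Then $h-u'\in L_w$ by Step~1.
\end{proof}

Connected monomials now allow us to compare the splittings obtained for different $w$, and
to remove the error term.

\begin{pro}\label{large}
If $e>d$, then $f$ splits.
\end{pro}

\begin{proof}
Call a monomial on $D$ \emph{full} if it has degree $e$. Suppose that a full monomial $m$
lies in $\cA(A,B)$ or $\cA(B,A)$, where $|B|\ge d/2$. Some $w\in B$ has degree at most
$2e/d$ in $m$, and $2e/d<e-d+2$ because $(e-d)(d-2)>0$. So at least $d-1$ edges do not
meet $w$, and
\begin{equation}\label{low}
mL_w=0\quad\text{for some }w\in B.
\end{equation}
Every nonzero vector of weight zero in $W$ has height $e$ on $D$. Hence
$\bigcap_wL_w=0$.

By Proposition~\ref{key}, for each $w$ we can write
$f\equiv\sum_\pi g_\pi^w\pmod{L_w}$, with $g_\pi^w\in W^\pi$. For each $\pi$, choose a
block $B$ with $|B|\ge d/2$ and an element $w\in B$, and put $g_\pi=g_\pi^w$. We claim that
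$m(f-g_\pi)=0$ for every full connected monomial $m$ with sides $\pi$. Indeed, $f-g_\pi$ is
fixed by all permutations of $B$, so by~\eqref{low} we may assume that $mL_w=0$ for the
chosen $w$. The claim then follows from Lemma~\ref{height}(b). By the same lemma,
$$f'=f-\sum_\pi g_\pi$$
is annihilated by every full connected monomial.

Now let $w$ be arbitrary, so that $f'\equiv\sum_\pi(g_\pi^w-g_\pi)\pmod{L_w}$. We show that
each term $u=g_\pi^w-g_\pi$ lies in $L_w$. Suppose not, and write $\pi=\{A,B\}$ with
$w\in B$. By Lemma~\ref{height}(b), $\cA(A,B-w)_{d-1}$ does not annihilate $u$. By
Lemma~\ref{generate}, it contains a monomial, connected on $D-w$, that does not annihilate
$u$. By (R1) and (R4), this monomial has a full multiple $m\in\cA(A,B)$ with $mu\ne0$.

We can arrange that $m$ is connected on $D$, and still has at least $d-1$ edges not
meeting $w$. For if $w$ is isolated, write $m=E_{ij}m_0$ with $m_0$ connected on $D-w$,
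which is possible since $e>d-2$. The operator $E_{wj}$ commutes with $m_0$ and annihilates
$u$, so
$$0\ne mu=[E_{iw},E_{wj}]m_0u=-E_{wj}E_{iw}m_0u,$$
and we may replace $m$ by $E_{iw}m_0$. Then $m$ annihilates $L_w$, and every $W^{\pi'}$
with $\pi'\ne\pi$. Hence $mf'=mu\ne0$, a contradiction.

It follows that $f'\in\bigcap_wL_w=0$, so $f=\sum_\pi g_\pi$.
\end{proof}

\begin{thm}\label{splits}
For every $d\ge1$, every admissible vector in a $\PGL_d$-module splits.
\end{thm}

\begin{proof}
For $d\le2$, the zero weight space is itself of the form $W^\pi$. For $d\ge3$, the
components of an admissible vector in irreducible summands are admissible, and the result
follows by induction from Propositions~\ref{small} and~\ref{large}.
\end{proof}

\subsection{The main result}

We return to the secant variety $\sigma=\overline{X+X}\subseteq\ext^kV$.

\begin{thm}\label{main}
For all $0<k<n$, the ideal of $\sigma$ is generated by the coordinates of
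$$E_{12}^2E_{13}E_{23}(z\otimes z\otimes z)\qquad\text{and}\qquad
E_{21}^2E_{31}E_{32}(z\otimes z\otimes z),$$
regarded as cubic polynomials in $z\in\ext^kV$.
\end{thm}

\begin{proof}
Let $I$ be the ideal of $\sigma$, and let $J$ be the ideal generated by these cubics.
Polynomials of degree $d$ are dual to symmetric tensors in $(\ext^kV)^{\otimes d}$, in such
a way that evaluation at $z$ corresponds to $z^{\otimes d}$.

The annihilator of $I_d$ is spanned by the tensors $(x+y)^{\otimes d}$ with $x,y\in X$.
Since $X$ is a cone, it is also spanned by the symmetrizations of
$x^{\otimes a}\otimes y^{\otimes(d-a)}$, $0\le a\le d$. By Proposition~\ref{span}, it
therefore consists of the symmetric tensors that split in $F_d$.

The annihilator of $J_d$ consists of all symmetric tensors when $d\le2$. For $d\ge3$, it
consists of the symmetric tensors that are annihilated by the two given operators, acting
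on the first three factors. In either case it is the space of admissible vectors of $F_d$.
The two annihilators are equal by Proposition~\ref{easy} and Theorem~\ref{splits}.
\end{proof}

\begin{exa}
For $k=2$, the second operator would remove three U's from a window that contains only
two, so it gives no equations. The first takes values in $\ext^5V\otimes V$, and by
Theorem~\ref{main} its coordinates span the same space as the $6\times6$ Pfaffians of $z$.
\end{exa}

\section{The coordinate ring of the secant variety}\label{sec4}

The same methods determine the $\GL(V)$-module structure of $\bbC[\sigma]$. The answer is
analogous to Raicu's formula for Segre--Veronese varieties~\cite{r}. Let $\mu$ be a
partition with $2l(\mu)\le d$ and $\mu_1\le\min(k,n-k)$. We write $\ka(\mu)$ for the
partition whose column lengths are obtained by adding $k$ to each of the $d$ entries of
$[\mu]$.

\begin{thm}\label{ring}
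For $d\ge1$, the degree $d$ part of $\bbC[\sigma]$ is a direct sum of the modules
$(S_{\ka(\mu)}V)^*$. The multiplicity of $(S_{\ka(\mu)}V)^*$ is the number of integers $j$
such that
$$2l(\mu)\le j\le\min(d,|\mu|),\qquad j\equiv|\mu|\pmod2 .$$
\end{thm}

\begin{proof}
For a $\PGL_d$-module $W$, let $\Sigma(W)$ be the space of $\fS_d$-fixed vectors that
split. We saw above that $\bbC[\sigma]_d$ is dual to $\Sigma(F_d)$. By~\eqref{skew} and
(R4), only the stated modules occur, and their multiplicities are
$c(\mu,d)=\dim\Sigma(W_{[\mu]})$. Put $c(\mu,d)=0$ if $2l(\mu)>d$. Let $e=|\mu|$. The case
$e=0$ is clear, so assume that $e\ge1$.

Let $\overline\cQ{}_d^e$ be the quotient of $\cQ_d^e$ by its intersection with the ideal
generated by the entries of $P_D$. By~\cite{kv}, as a module for
$\GL_e\times\GL_e\times\GL_d$ it is the direct sum of
$S_\al\bbC^e\otimes S_\be\bbC^e\otimes W_\la$ over the partitions $\al,\be$ of $e$ with
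$l(\al)+l(\be)\le d$. Here the positive entries of $\la$ are the parts of $\al$, and its
negative entries are the negatives of the parts of $\be$. So $c(\mu,d)$ is the multiplicity
of $S_\mu\bbC^e\otimes S_\mu\bbC^e$ in $\Sigma(\overline\cQ{}_d^e)$.

Suppose that $2l(\mu)\le d\le e$. By Lemma~\ref{tree}, a nonzero vector of
$W_{[\mu]}^\pi$ is not annihilated by some tree. By Lemma~\ref{height}(b), this tree has
sides $\pi$, and annihilates the spaces belonging to all other splittings. So the sum of
the $W_{[\mu]}^\pi$ is direct. The splittings whose smaller block has size $a$ contribute
one $\fS_d$-fixed vector when $l(\mu)\le a<d/2$, and none when $a<l(\mu)$. When $a=d/2$, a
permutation exchanging the blocks $A$ and $B$ acts on $W_{[\mu]}^\pi$ by $(-1)^e$, because
$P_B=-P_A$ in the quotient. So these splittings contribute one vector if $e$ is even, and
none if $e$ is odd. This gives the formula, with $j=2a$ for even $e$ and $j=2a+1$ for odd
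$e$. The formula also holds when $2l(\mu)>d$, as both sides are zero.

Now suppose that $d>e$. As in the proof of Proposition~\ref{small}, setting $x_d=y_d=0$ is
injective on the $\fS_d$-fixed vectors of weight zero in $\cQ_d^e$. By considering orbit
sums of monomials, we see that it is a bijection onto the corresponding subspace of
$\cQ_{d-1}^e$. The same is true for polynomials of degree $e-1$ in each set of variables,
so the bijection passes to the quotients. It carries $\Sigma(\overline\cQ{}_d^e)$ onto
$\Sigma(\overline\cQ{}_{d-1}^e)$, by~\eqref{lift}. Hence $c(\mu,d)=c(\mu,d-1)$, and the
result follows.
\end{proof}

\begin{exa}
For $k=3$, $n=6$ and $d=4$, the partitions $\mu$ that occur are $\emptyset$, $(2)$, $(3)$,
$(2,2)$, $(3,1)$ and $(3,3)$, each with multiplicity one. The corresponding dimensions have
sum
$$4116+3969+175+405+189+1=8855=\binom{23}{4},$$
as they must, since here $\sigma$ is the whole of the $20$-dimensional space
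$\ext^3\bbC^6$.
\end{exa}

\section{Sums of two $\tau$-functions for the KP hierarchy}\label{sec5}

Let $\tau=\sum_\ka z_\ka s_\ka$ be a power series in $p_1,p_2,\ldots$, where the sum is over
all partitions. On tensor powers of the space of such series, define
$$\Om_{ij}^{(s)}=[t^{-s}]\,(\bB(t)\text{ in factor }i)\,
(\bB^{\perp}(t^{-1})\text{ in factor }j),$$
where $\bB^\perp(t)=\sum_r\bB_r^\perp t^r$, and $[t^{-s}]$ extracts the coefficient of
$t^{-s}$. This operator lowers the total degree by $s$, so each coefficient of its value is
a finite sum. By definition, $\tau$ is a $\tau$-function for the KP hierarchy if
$\Om_{12}^{(1)}(\tau\otimes\tau)=0$; see~\cite[Section~5]{cg}. The corresponding statement
for sums is as follows.

\begin{thm}\label{kp}
The ideal of polynomials in the $z_\ka$ that vanish on every sum of two $\tau$-functions
for the KP hierarchy is generated by the Schur function coefficients of
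$$\Om_{12}^{(3)}\Om_{12}^{(1)}\Om_{13}^{(2)}\Om_{23}^{(1)}(\tau\otimes\tau\otimes\tau)
\qquad\text{and}\qquad
\Om_{21}^{(3)}\Om_{21}^{(1)}\Om_{31}^{(2)}\Om_{32}^{(1)}(\tau\otimes\tau\otimes\tau).$$
\end{thm}

\begin{proof}
By~\eqref{dict} and~\eqref{switch}, $E_{ij}$ acts on
$\ext^{k_1}V\otimes\cdots\otimes\ext^{k_d}V$ as $\pm\Om_{ij}^{(k_i-k_j+1)}$. So, up to sign,
the two operators in the statement are those of Theorem~\ref{main}, with switches allowed in
all positions $q\in\bbZ$.

A switching operator preserves the total number of U's in each position, summed over the
codes. Fix $k$ and $n$, and consider the coefficients indexed by tuples of codes in which
all positions $q\le0$ hold U and all positions $q>n$ hold R. These involve only the $z_\ka$
for which $\ka$ fits in the $k\times(n-k)$ rectangle, and they are precisely the cubics of
Theorem~\ref{main}. Every coefficient arises in this way for some $k$ and $n$.

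The same argument, applied to~\eqref{pluck}, shows that the truncations of $\tau$-functions
to this rectangle are exactly the points of $X$. Hence a polynomial in these $z_\ka$
vanishes on all sums of two $\tau$-functions if and only if it vanishes on $\sigma$. Each
polynomial involves only the variables of some rectangle, and the result follows from
Theorem~\ref{main}.
\end{proof}

\end{document}
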